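\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\oN}{\overline N}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[Localization for the skew-shift]{Localization at all couplings for skew-shift operators with piecewise monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

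\begin{document}

\begin{abstract}
We show that Schr\"odinger operators over the skew-shift with piecewise monotone, anti-Lipschitz sampling functions have positive Lyapunov exponent at every energy and exhibit Anderson localization, at every coupling and for every irrational frequency.
\end{abstract}
\maketitle

\section{Introduction and main results}

In one dimension, an arbitrarily weak random potential makes the Lyapunov exponent positive and localizes all states. A weak analytic quasiperiodic potential with Diophantine frequency does neither. The standard test of how much randomness is really needed is the operator on $\ell^2(\Z)$
\begin{equation}\label{eq_h}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+f(p(n))\psi(n),\qquad p(n)=\alpha_dn^d+\dots+\alpha_1n+\alpha_0,
\end{equation}
where $f$ is $1$-periodic and $d\ge2$. For irrational $\alpha_d$, this potential is generated by the skew-shift on $\T^d$, a system of zero entropy which is not even weakly mixing.

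Such operators have nevertheless long been expected to behave like random ones. For $d=2$ and $f(x)=2\lambda\cos2\pi x$, the conjecture is that, for every $\lambda\ne0$, the Lyapunov exponent is positive at all energies and Anderson localization holds for almost all values of the parameters; see \cite{HLS,DS}. At large coupling, localization for analytic $f$ is due to Bourgain, Goldstein and Schlag \cite{BGS}. Much less is known at small coupling. Bourgain \cite{Bo} found some point spectrum for a set of frequencies of positive measure. Kr\"uger obtained partial positivity results for large $d$ \cite{Kr1}, and treated a CMV analogue with a special symmetry together with a Schr\"odinger example derived from it \cite{Kr2,Kr3}. Very recently, Shi and Wen \cite{SW} proved localization at all couplings for the kicked rotor potential $\tan\pi(\theta+n^2\alpha)$, using the Cayley transform that is available for the tangent.

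Here we establish both parts of the conjectured picture for all piecewise monotone sampling functions with an anti-Lipschitz bound. Let
\begin{equation}\label{eq_f1}
f\colon\R\to\R,\qquad f(x+1)=f(x),\qquad \int_0^1\log(1+|f(x)|)\,dx<\infty.
\end{equation}
Assume that there are $\gamma>0$ and a $\Z$-periodic set $\cB\subset\R$ of \emph{break points}, with $1\le J<\infty$ points per period, such that
\begin{equation}\label{eq_f2}
f(t)-f(s)\ge\gamma(t-s)\qquad\text{whenever } s<t\text{ and }[s,t]\cap\cB=\varnothing.
\end{equation}
The function $f$ may be unbounded near $\cB$, and its values on $\cB$ are arbitrary. The class is invariant under multiplication by any $\lambda>0$, so no coupling constant appears below. For irrational $\alpha_d$, let $L(E)$ be the Lyapunov exponent, see \eqref{eq_thouless}. It depends only on $f$, $d$ and $\alpha_d$.

\begin{theorem}\label{th_pos}
Assume \eqref{eq_f1}--\eqref{eq_f2}, and let $d\ge2$ and $\alpha_d\notin\mathbb Q$. Then $\inf_{E\in\R}L(E)>0$.
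\end{theorem}

Localization requires only one typical parameter, which can be any non-constant coefficient.

\begin{theorem}\label{th_loc}
Assume \eqref{eq_f1}--\eqref{eq_f2} and $d\ge2$. Fix $k\in\{1,\dots,d\}$ and all coefficients of $p$ other than $\alpha_k$. If $k<d$, suppose that $\alpha_d\notin\mathbb Q$. Then, for almost every $\alpha_k$, the operator \eqref{eq_h} has pure point spectrum, and every eigenfunction $\psi$ with eigenvalue $E$ satisfies
\begin{equation}\label{eq_decay}
\limsup_{|n|\to\infty}\frac{\log(|\psi(n)|+|\psi(n+1)|)}{|n|}\le-L(E)<0.
\end{equation}
If $f$ is bounded, the limit exists and equals $-L(E)$.
\end{theorem}

Thus the potential $f(\alpha n^2+yn+x)$ is localized for every irrational $\alpha$, every $x$ and almost every $y$. It is also localized for every $(x,y)$ and almost every $\alpha$. If $x$ is typical as well, the decay is semi-uniform.

\begin{theorem}\label{th_sule}
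Assume \eqref{eq_f1}--\eqref{eq_f2}, and fix $\alpha_2,\dots,\alpha_d$ with $\alpha_d\notin\mathbb Q$. For almost every $(\alpha_0,\alpha_1)$ and all $K,\ep>0$ there is $C$ with the following property. If $\psi$ is a normalized eigenfunction with eigenvalue $E\in[-K,K]$, and $|\psi|$ is maximal at $m$, then
$$
|\psi(n)|\le Ce^{\ep|m|}e^{-(L(E)-\ep)|n-m|},\qquad n\in\Z.
$$
\end{theorem}

For bounded $f$ this implies dynamical localization, that is, exponential decay in $n$ of $\sup_t|\langle\delta_n,e^{-itH}\delta_0\rangle|$, by \cite[Section 7]{DJLS}.

The simplest example is the sawtooth $f(x)=\lambda\{x\}$. As far as we know, no bounded $f$ was previously known to give localization on the whole spectrum of \eqref{eq_h} at all couplings. The choice $f(x)=-\lambda\cot\pi x$, $d=k=2$, includes the model of \cite{SW}. The theorems also apply to $g(x)+\ep\{Mx\}$, where $g$ is any periodic Lipschitz function, $\ep>0$ is arbitrary, and the integer $M$ exceeds $\operatorname{Lip}(g)/\ep$. In particular, they hold for explicit, arbitrarily small perturbations of $2\lambda\cos2\pi x$. We do \emph{not} treat the cosine itself, since monotonicity is used throughout.

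Monotone potentials over rotations ($d=1$, $J=1$) were studied in \cite{JK1,Ka,JK2} and, with weaker monotonicity assumptions, in \cite{JLS}. In that setting Jitomirskaya and Kachkovskiy \cite{JK2} proved localization on the set where $L(E)$ exceeds the exponential rate of rational approximation of the frequency. By Theorem \ref{th_loc}, the skew-shift has no arithmetic threshold of this kind in $\alpha_d$.

The starting point of our proof is the central idea of \cite{JK2}. The box eigenvalues can be arranged into monotone branches, as first observed in \cite{Ka}, and their counting function hardly depends on the phase. The Thouless formula then gives large deviation estimates for determinants without any analyticity. In \cite{JK2}, both the control of the counting function and the exclusion of resonances come from the structure of rotation orbits, which is absent here. The following steps replace it.
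\begin{enumerate}
\item We prove that the counting function is nearly independent of the phase by a second moment estimate (Theorem \ref{th_rigid}). A one-sided Lipschitz bound turns this into an estimate at each fixed phase. No Diophantine condition is involved.
\item Non-determinism caused by a jump, as in Damanik and Killip \cite{DK}, can only give $L(E)>0$ for almost every $E$. That is not enough at a fixed phase. We work at a single energy instead. If $L(E)=0$, there is an invariant section in the upper half-plane; this step follows Kotani theory \cite{Si} and Avila and Krikorian \cite{AK}. We then rule out such a section by a comparison of rotation angles (Proposition \ref{prop_nosection}).
\item Double resonances are excluded because branches in distant boxes move at very different speeds. This is a version of the steep line argument of Bourgain and Goldstein \cite{BG}, in which monotonicity and bounded variation replace semi-algebraic estimates. The final deduction of localization from two boxes is standard; compare \cite{BG,JZ,SW}.
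\end{enumerate}

\section{Some preliminaries: skew-shifts, monotone branches, and the density of states}

Boxes $I$ are finite intervals of integers. Unless stated otherwise, constants $C$ depend only on $f$ and $k$. We put $\Gamma=J/\gamma$.

\subsection{The skew-shift}
Fix an irrational $\alpha_d$. Let $X\cong\T^d$ be the set of real polynomials of degree $d$ with leading coefficient $\alpha_d$, the other coefficients being taken modulo $1$. Write $\E$ for the integral over $X$ with respect to Haar measure. The skew-shift $(Tq)(n)=q(n+1)$ preserves this measure and commutes with the translations $q\mapsto q+x$.

Since $d\ge2$, the constant and linear coefficients of $q$ are independent and uniform. Hence
\begin{equation}\label{eq_pair}
(q(n),q(n'))\text{ is uniformly distributed on }\T^2\text{ for }n\ne n'.
\end{equation}
Any nontrivial integer combination of the lower coefficients of $T^np$ is a non-constant polynomial in $n$ with irrational leading coefficient. By Weyl's theorem \cite[Chapter 1]{KN}, the forward and backward orbits of every $p\in X$ are therefore equidistributed. Consequently, for every Riemann integrable $F$,
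\begin{equation}\label{eq_weyl}
\max_{I\subset[-R,R]}\Big|\sum_{n\in I}F(T^np)-|I|\,\E F\Big|=o(R).
\end{equation}

\subsection{Monotone branches}
For $\phi\in\R^I$, let $H_I(\phi)$ be the Dirichlet restriction to $I$ of the operator with potential $V_n=f(\phi_n)$. Its eigenvalues are $E_1<\dots<E_{|I|}$. Put
$$
P_I(\phi,E)=\det(H_I(\phi)-E),\quad N_I(\phi,E)=\#\{j\colon E_j<E\},\quad \oN_I(\phi,E)=\int_0^1N_I(\phi+x,E)\,dx,
$$
where $x$ is added to all entries, and $P_\varnothing=1$. We omit $\phi$ when it consists of the values of the polynomial under consideration.

Removing one bond is a perturbation with one positive and one negative eigenvalue. Thus, for adjacent boxes,
\begin{equation}\label{eq_add}
|N_{I\cup I'}-N_I-N_{I'}|\le1,\qquad|\oN_{I\cup I'}-\oN_I-\oN_{I'}|\le1.
\end{equation}
If $V_{(1)}\le V_{(2)}\le\dots$ are the values of the potential on $I$, then
\begin{equation}\label{eq_two}
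|E_j-V_{(j)}|\le2.
\end{equation}

The function $\nu(t)=\sum_{\beta\in\cB\cap[0,1)}\lfloor t-\beta\rfloor$ counts break points: $\nu(t')-\nu(t)=\#(\cB\cap(t,t'])$. The difference $Jt-\nu(t)$ is $1$-periodic with values in $[0,2J]$. Define the \emph{lifted counting function} and the \emph{branches} by
$$
\cN_I(\phi,E)=N_I(\phi,E)-\sum_{n\in I}\nu(\phi_n),\qquad \Lambda_i(\phi)=\sup\{E\colon\cN_I(\phi,E)<i\},\quad i\in\Z.
$$
Then $\Lambda_i=E_j$ with $j=i+\sum\nu(\phi_n)$, where $E_j=-\infty$ for $j\le0$ and $E_j=+\infty$ for $j>|I|$. In particular, along a segment $\phi+tv$ with $0\le t\le1$ and $v\in\Z^I$,
\begin{equation}\label{eq_number}
\text{at most }|I|+J\sum_{n\in I}|v_n|\text{ branches take a finite value.}
\end{equation}
The next lemma is a multi-parameter form of \cite[Proposition 3.1]{JK2}.

\begin{lemma}\label{lem_mono}
Let $\delta\ge0$. Suppose that $\phi,\phi'$ have no entries in $\cB$ and $\phi'_n\ge\phi_n+\delta$ for all $n\in I$. Then
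$$
\cN_I(\phi',E+\gamma\delta)\le\cN_I(\phi,E),\qquad\Lambda_i(\phi')\ge\Lambda_i(\phi)+\gamma\delta.
$$
\end{lemma}
\begin{proof}
Let $r=\sum(\nu(\phi'_n)-\nu(\phi_n))$. By \eqref{eq_f2}, $f(\phi'_n)\ge f(\phi_n)+\gamma\delta$ at all but at most $r$ sites. Hence $H_I(\phi')\ge H_I(\phi)+\gamma\delta$ as forms on a subspace of codimension at most $r$. The min-max principle gives $N_I(\phi',E+\gamma\delta)\le N_I(\phi,E)+r$. This is the first inequality, and the second follows from it.
\end{proof}

\begin{cor}\label{cor_wegner}
The function $\oN_I(\phi,E)$ is continuous in $\phi$ and Lipschitz in $E$ with constant $\Gamma|I|$.
\end{cor}
\begin{proof}
Let $\phi'_n\ge\phi_n+\delta$ for all $n$. Apply Lemma \ref{lem_mono} to $\phi+x$ and $\phi'+x$, and integrate in $x$:
$$
\oN_I(\phi',E+\gamma\delta)\le\oN_I(\phi,E)+J\sum_{n\in I}(\phi'_n-\phi_n).
$$
Adding a constant to $\phi$ does not change $\oN_I$. The choice $\phi'=\phi+\delta$ thus gives the Lipschitz bound. If $\max|\tilde\phi_n-\phi_n|\le\ep$, the choice $\phi'=\tilde\phi+\ep$, $\delta=0$ gives $\oN_I(\tilde\phi,E)\le\oN_I(\phi,E)+2J|I|\ep$. Continuity follows by symmetry.
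\end{proof}

\subsection{The density of states and the Lyapunov exponent}
By \eqref{eq_add}, the limit $N(E)=\lim_\ell\ell^{-1}\E N_{[1,\ell]}(E)$ exists, and the $\ell$-th term differs from it by at most $1/\ell$. Since $\E N_I=\E\oN_I$, Corollary \ref{cor_wegner} shows that $N$ is Lipschitz with constant $\Gamma$. By \eqref{eq_two}, the tails of the measures $\ell^{-1}d\,\E N_{[1,\ell]}$ and $dN$ are dominated by those of the distribution of $|f|+2$. Hence $dN$ is a probability measure, and
\begin{equation}\label{eq_thouless}
L(z)=\int\log|z-t|\,dN(t)
\end{equation}
is finite and continuous on $\C$ and tends to $+\infty$ as $z\to\infty$. By the Thouless formula \cite[Section 11]{PF}, this is the usual Lyapunov exponent. Only \eqref{eq_thouless} will be used. The same bounds on the tails and on the density give, for $\eta>0$,
\begin{equation}\label{eq_L}
L(E+i\eta)=\lim_{\ell\to\infty}\frac1\ell\,\E\log|P_{[1,\ell]}(E+i\eta)|,\qquad L(E+i\eta)-L(E)\le\pi\Gamma\eta.
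\end{equation}
For the last inequality, note that $\frac12\int_\R\log(1+\eta^2/t^2)\,dt=\pi\eta$.

\begin{lemma}\label{lem_ids}
For every $p\in X$ and $K>0$, we have $\oN_I(E)=|I|N(E)+o(R)$ uniformly in $I\subset[-R,R]$ and $|E|\le K$.
\end{lemma}
\begin{proof}
Fix $E$ and $\ell$. Tile $I$, up to its ends, by boxes of length $\ell$ in each of the $\ell$ possible ways. Averaging \eqref{eq_add} over the tilings gives
$$
\oN_I(E)=\frac1\ell\sum_{n\in I}\oN_{[n+1,n+\ell]}(E)+O(R/\ell+\ell).
$$
The summand is a continuous function of $T^np$. By \eqref{eq_weyl}, the right hand side equals $|I|N(E)+O(R/\ell)+o(R)$, and $\ell$ is arbitrary. Uniformity in $E$ follows from the Lipschitz bounds.
\end{proof}

\section{Positivity of the Lyapunov exponent}

Let $\C_+$ be the open upper half-plane. An \emph{invariant section} at $E\in\R$ is a measurable map $m\colon X\to\C_+$ such that
\begin{equation}\label{eq_section}
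m(Tq)=E-f(q(0))-\frac1{m(q)}\qquad\text{for almost every }q.
\end{equation}

\begin{prop}\label{prop_section}
If $L(E)\le0$, then there is an invariant section at $E$.
\end{prop}

\begin{prop}\label{prop_nosection}
There is no invariant section at any $E\in\R$.
\end{prop}

Together these show that $L(E)>0$ for all $E$. Since $L$ is continuous and tends to $+\infty$, Theorem \ref{th_pos} follows.

\subsection{Construction of a section: proof of Proposition \ref{prop_section}}
Let $z=E+i\eta$ with $\eta>0$, and $V_n=f(q(n))$. Define the Weyl function
$$
m_\eta=-\frac1{(H_{(-\infty,-1]}-z)^{-1}(-1,-1)}=-\lim_{\ell\to\infty}\frac{P_{[-\ell,-1]}(z)}{P_{[-\ell,-2]}(z)}.
$$
It satisfies $m_\eta\circ T=z-V_0-1/m_\eta$. Both $m_\eta$ and its approximants have imaginary part at least $\eta$ and modulus at most $|z-V_{-1}|+1/\eta$. Hence $\log|m_\eta|$ and $\log\Im m_\eta$ are integrable. Dominated convergence and \eqref{eq_L} give $\E\log|m_\eta|=L(z)$.

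Taking imaginary parts in the recursion, we obtain
$$
\rho_\eta:=1-\frac{\eta}{\Im m_\eta\circ T}=\frac{\Im m_\eta}{|m_\eta|^2\,\Im m_\eta\circ T}\in(0,1).
$$
Since $L(E)\le0$, \eqref{eq_L} implies
\begin{equation}\label{eq_kotani}
\eta\,\E\frac1{\Im m_\eta}=\E(1-\rho_\eta)\le-\E\log\rho_\eta=2L(z)\le2\pi\Gamma\eta.
\end{equation}

For $w\in\C_+$, let $M(w)$ be the real symmetric matrix of the quadratic form
$$
\xi\mapsto\frac{(\xi_1\Re w+\xi_2)^2}{\Im w}+\xi_1^2\,\Im w=\frac{|w\xi_1+\xi_2|^2}{\Im w}.
$$
The map $M$ is a bijection from $\C_+$ onto the positive definite matrices of determinant one. With $A=\left(\begin{smallmatrix}E-V_0&-1\\1&0\end{smallmatrix}\right)$, we have $AM(w)A^{\top}=M(E-V_0-1/w)$. The points $E-V_0-1/m_\eta$ and $m_\eta\circ T$ have the same real part, and the ratio of their imaginary parts is $\rho_\eta$. Therefore
\begin{equation}\label{eq_compare}
\rho_\eta M(m_\eta\circ T)\le AM(m_\eta)A^\top\le\rho_\eta^{-1}M(m_\eta\circ T).
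\end{equation}

Put $M_\eta=\rho_\eta M(m_\eta)$. By \eqref{eq_kotani},
$$
\E\tr M_\eta=\E\Big(\frac{\rho_\eta}{\Im m_\eta}+\frac1{\Im m_\eta\circ T}\Big)\le4\pi\Gamma,
$$
and $\rho_\eta\to1$ almost everywhere along $\eta=2^{-j}$. Koml\'os's theorem \cite{Ko} states that an $L^1$-bounded sequence has a subsequence such that the Ces\`aro means of it, and of all its further subsequences, converge almost everywhere to an integrable function. Apply it to the entries of $M_{2^{-j}}$, and call the limit $M_\infty$.

By \eqref{eq_compare}, the positive matrices $AM_\eta A^\top$ and $M_\eta\circ T$ bound each other up to factors tending to $1$. Hence $AM_\infty A^\top=M_\infty\circ T$. Since $\sqrt{\det}$ is concave on positive matrices and $\det M_\eta=\rho_\eta^2\to1$, we have $\det M_\infty\ge1$. This determinant is $T$-invariant. The map $m$ defined by $M(m)=M_\infty/\sqrt{\det M_\infty}$ therefore satisfies \eqref{eq_section}.\qed

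\subsection{Comparison of rotation angles: proof of Proposition \ref{prop_nosection}}
Suppose that $m$ is an invariant section. We compare the orbits of $q$ and $q+\delta$, which have the same mean rotation. The shift by $\delta$ increases the rotation at every site, except where a break point is crossed. One such crossing can be made invisible by using a solution that vanishes there, and two crossings are rare.

\smallskip
\emph{Step 1: an identity.} For small $\delta>0$ put
$$
m_n=m(T^nq),\quad m'_n=m(T^nq+\delta),\quad V_n=f(q(n)),\quad V'_n=f(q(n)+\delta),\quad h_n=V_n'-V_n.
$$
Let $v\ne0$ be a real solution of $v_{n+1}+v_{n-1}+V'_nv_n=Ev_n$. Introduce the Pr\"ufer-type variables $\zeta_n=v_n-\overline{m_n}\,v_{n-1}$ and $\zeta'_n=v_n-\overline{m'_n}\,v_{n-1}$. From \eqref{eq_section},
\begin{equation}\label{eq_zeta}
\zeta'_{n+1}=\zeta'_n/\overline{m'_n},\qquad\zeta_{n+1}+h_nv_n=\zeta_n/\overline{m_n}.
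\end{equation}
The numbers $\zeta_n$ and $\zeta'_n$ are either equal and nonzero, or lie in the same open half-plane bounded by $\R$. The same holds for $\zeta_{n+1}$ and $\zeta_{n+1}+h_nv_n$. Thus the principal arguments
$$
\chi_n=\Arg\frac{\zeta_n}{\zeta'_n},\qquad\tau_n=\Arg\frac{\zeta_{n+1}}{\zeta_{n+1}+h_nv_n}
$$
lie in $(-\pi,\pi)$. By \eqref{eq_zeta},
\begin{equation}\label{eq_identity}
\tau_n=\chi_{n+1}-\chi_n+\Arg m'_n-\Arg m_n
\end{equation}
modulo $2\pi$. Both sides are continuous functions of $(m_n,m'_n,V_n,h_n,v_{n-1},v_n)$ on the connected set $\C_+^2\times\R^2\times(\R^2\setminus\{0\})$. They vanish when $m_n=m'_n$ and $h_n=0$. So \eqref{eq_identity} holds exactly. If $v_n=0$, then $\tau_n=0$. Otherwise
\begin{equation}\label{eq_tau}
\tau_n=\int_{t_n}^{t_n+h_n}\frac{\Im m_{n+1}}{|s-m_{n+1}|^2}\,ds,\qquad t_n=\frac{v_{n+1}}{v_n}.
\end{equation}

\smallskip
\emph{Step 2: an upper bound.} Since $|\zeta'_n|\ge|v_{n-1}|\Im m'_n$, we have $|\zeta_n/\zeta'_n-1|\le|m_n-m'_n|/\Im m'_n$. Hence, for any measurable choice of $v=v(q)$,
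$$
\E|\chi_n|\le\pi\,\E\min\Big\{1,\frac{|m_0-m'_0|}{\Im m'_0}\Big\}=:\ep(\delta).
$$
Translations of a measurable function converge to it in measure, and the law of $m_0'$ does not depend on $\delta$. Therefore $\ep(\delta)\to0$ as $\delta\to0$. Also $\E\Arg m'_n=\E\Arg m_n$. Summing \eqref{eq_identity}, we obtain for every $\ell$
\begin{equation}\label{eq_upper}
\E\sum_{n=0}^{\ell-1}\tau_n\le2\ep(\delta).
\end{equation}

\smallskip
\emph{Step 3: a lower bound.} Let $\ell$ be even. Call $n$ a \emph{jump site} if $[q(n),q(n)+\delta]$ meets $\cB$. This has probability at most $J\delta$. Let $Z$ be the number of jump sites in $[0,\ell-1]$. Choose $v$ to vanish at the first of them, or at $-1$ if $Z=0$, and to equal $1$ at the next site. The jump sites then contribute at least $-\pi\max\{Z-1,0\}\ge-\pi\binom Z2$ to $\sum\tau_n$. By \eqref{eq_pair},
$$
\E\binom Z2\le\tfrac12(J\ell\delta)^2.
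$$
At all other sites $h_n\ge\gamma\delta$, and so $\tau_n\ge0$.

Choose $\kappa\ge1$, independently of $\delta$, so that each of the events $\{|m|\le\kappa,\ \Im m\ge1/\kappa\}$ and $\{|E-V_0|\le\kappa\}$ has probability at least $7/8$. Assume $J\delta\le1/16$ and $\gamma\delta\le1$. For each $n$, the following hold simultaneously with probability at least $1/2$: neither $n$ nor $n+1$ is a jump site; both $m_{n+1}$ and $m_{n+2}$ satisfy the above bounds; and $|E-V'_{n+1}|\le\kappa$.

On this event, if $|v_{n+1}|\le|v_n|$ then $|t_n|\le1$. Otherwise $|t_{n+1}|\le\kappa+1$. In either case \eqref{eq_tau} gives
$$
\tau_n+\tau_{n+1}\ge c_0\delta,\qquad c_0=\frac{\gamma}{16\kappa^3}.
$$
Summing over even $n\in[0,\ell-1]$ and comparing with \eqref{eq_upper}, we find
$$
\frac{c_0}4\,\ell\delta-\frac{\pi J^2}2(\ell\delta)^2\le2\ep(\delta).
$$
Take $\delta=c_0/(4\pi J^2\ell)$ and let $\ell\to\infty$. The left hand side equals $c_0^2/(32\pi J^2)>0$, while the right hand side tends to zero. This is a contradiction.\qed

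\section{Rigidity of the counting functions}

From now on we are in the setting of Theorem \ref{th_loc}. Write $y=\alpha_k\in[0,1]$ and $p(n)=\theta_n+yn^k$, where $\theta$ is fixed. We discard the countably many $y$ for which $p(n)\in\cB$ for some $n\ne0$, or for which $\alpha_d$ is rational. Put $c=1/(28k)$. The goal of this section is the following replacement for the counting estimates of \cite[Section 3]{JK2}.

\begin{theorem}\label{th_rigid}
For almost every $y$ and all sufficiently large $R$,
$$
|N_I(E)-\oN_I(E)|\le CR^{1-c}\qquad\text{for all }I\subset[-R,R],\ |E|\le R^c.
$$
\end{theorem}

Fix $I\subset[1,R]$ and $E\in[-\infty,\infty)$, with the convention $N_I(\phi,-\infty)=0$. For $\phi_n=x+yn^k+\theta_n$, define
$$
\Phi_I(x,y)=\cN_I(\phi,E)+J\sum_{n\in I}\phi_n,\qquad\Psi_I(x,y)=\Phi_I(x,y)-\int_0^1\Phi_I(x',y)\,dx'.
$$
These functions are $\Z^2$-periodic, and $|\Psi_I|\le3J|I|$. Points at which some $\phi_n$ belongs to $\cB$ form a null set. They are omitted below, also when computing variations.

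\begin{lemma}\label{lem_var}
We have $\iint_{\T^2}\Psi_I^2\,dx\,dy\le CR^{2-7c}$.
\end{lemma}
\begin{proof}
Let $\ell=\lceil R^{1/4}\rceil$. Split $I$ into consecutive boxes $I_a$ of length $\ell$, indexed by their left endpoints $a$; the last one may be shorter. By \eqref{eq_add},
\begin{equation}\label{eq_blocks}
\Big|\Psi_I-\sum_a\Psi_{I_a}\Big|\le2R/\ell\le2R^{3/4}.
\end{equation}
Write $\Psi_{I_a}(x,y)=F_a(x+a^ky,y)$. In the variables $u=x+a^ky$ and $y$, the phases in $I_a$ are $u+(n^k-a^k)y+\theta_n$. They are non-decreasing in $y$.

By Lemma \ref{lem_mono}, for fixed $u$ the function $\Phi_{I_a}$ is the sum of a non-increasing function of $y$ and a linear function with slope
$$
W=J\sum_{n\in I_a}(n^k-a^k)\le C\ell^2R^{k-1}.
$$
Being periodic, it has variation at most $2W$ on $[0,1]$. The same is then true of its average over $u$. Thus $F_a(u,\cdot)$ has variation at most $4W$. Also $|F_a|\le3J\ell$ and $\int_0^1F_a(u,y)\,du=0$.

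Let $a<a'$ and $M=(a')^k-a^k\ge(a'-a)^k$. The function $K_{u,v}(y)=F_a(u,y)F_{a'}(u+v,y)$ has variation at most $C\ell^3R^{k-1}$. The substitution $y=(v+s)/M$ gives
$$
\iint\Psi_{I_a}\Psi_{I_{a'}}=\iint F_a(u,y)F_{a'}(u+My,y)\,du\,dy=\int_0^1\!\!\int_0^1\frac1M\sum_{s=0}^{M-1}K_{u,v}\Big(\frac{v+s}M\Big)\,dv\,du.
$$
The Riemann sum differs from $\int_0^1K_{u,v}(y)\,dy$ by at most the variation divided by $M$. This last integral has mean zero in $v$. Therefore
$$
\Big|\iint\Psi_{I_a}\Psi_{I_{a'}}\Big|\le\frac{C\ell^3R^{k-1}}{(a'-a)^k}.
$$

Put $D=R^{1-1/(2k)}$. There are at most $C(R/\ell)^2$ pairs with $|a-a'|>D$, and each contributes at most $C\ell^3R^{-1/2}$. There are at most $CRD/\ell^2$ other pairs, and each contributes at most $C\ell^2$. Together with \eqref{eq_blocks}, this gives
$$
\iint\Psi_I^2\le C\big(R^{7/4}+R^{2-1/(2k)}+R^{3/2}\big)\le CR^{2-1/(4k)}.\qedhere
$$
\end{proof}

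\begin{proof}[Proof of Theorem \ref{th_rigid}]
We first pass to the phase $x=0$, as in LeVeque's discrepancy inequality \cite[Chapter 2]{KN}. By Lemma \ref{lem_mono},
$$
\Psi_I(x',y)\le\Psi_I(x,y)+JR(x'-x)\qquad\text{for }x'\ge x.
$$
Let $h=|\Psi_I(0,y)|$. Then $|\Psi_I(\cdot,y)|\ge h/2$ on an interval of length $h/(3JR)\le1$. This interval lies to the left of $0$ if $\Psi_I(0,y)>0$, and to the right otherwise. Hence $h^3\le12JR\int_0^1\Psi_I^2\,dx$. Lemma \ref{lem_var} and Chebyshev's inequality yield
$$
|\{y\colon|\Psi_I(0,y)|>R^{1-c}\}|\le CR^{-4c}.
$$

Apply this with $I=[1,n]$, where $n\le R$ is a multiple of $\lfloor R^{1-c}\rfloor$. Let $E$ be either $-\infty$ or a point of $R^{-c}\Z$ with $|E|\le R^c+1$. There are at most $CR^{3c}$ choices, so the total exceptional measure is at most $CR^{-c}$. This is summable over $R\in2^{\mathbb N}$. The value of $\Psi_I(0,y)$ at $E$ minus its value at $-\infty$ is $N_I(E)-\oN_I(E)$. By the Borel--Cantelli lemma, for almost every $y$ and all large dyadic $R$, the required bound holds for all these $I$ and $E$.

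Adding one site changes $N_I$ and $\oN_I$ by at most $1$, by interlacing. Moreover, $N_I$ is monotone in $E$, and $\oN_I$ is Lipschitz with constant $\Gamma R$. The bound therefore extends to all $I=[1,n]\subset[1,R]$ and all $|E|\le R^c$. Boxes $[-n,-1]$ are treated by replacing $\theta_n$ with $\theta_{-n}$ and $y$ with $(-1)^ky$. General boxes follow from \eqref{eq_add}. For general $R$, use the next power of $2$.
\end{proof}

Combining this with Lemma \ref{lem_ids} and Corollary \ref{cor_wegner}, we obtain the two estimates needed below.

\begin{cor}\label{cor_count}
Let $y$ be as in Theorem \ref{th_rigid}, and let $K>0$. For large $R$, uniformly in $I\subset[-R,R]$, $|E|\le K$ and $0<s\le1$,
\begin{gather}
N_I(E)=|I|N(E)+o(R),\label{eq_macro}\\
\#\{j\colon|E_j-E|<s\}\le2\Gamma s|I|+CR^{1-c}.\label{eq_micro}
\end{gather}
\end{cor}

\section{Large deviations for box determinants}

Fix $y$ as in Theorem \ref{th_rigid}, and fix $K>0$. All terms $o(R)$ below are uniform in $I\subset[-R,R]$ and $|E|\le K$. Call $I$ \emph{$(E,R)$-resonant} if
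$$
\dist(E,\sigma(H_I))<\exp(-R^{c/2}).
$$
Exceptionally large values of the potential are recorded by the additive quantity
$$
S_I=\sum_{n\in I}\log^+|V_n|-|I|\int_0^1\log^+|f|.
$$

\begin{theorem}\label{th_ldt}
We have $S_I\ge-o(R)$, with $S_I=o(R)$ if $f$ is bounded. Moreover,
\begin{equation}\label{eq_ldt}
\log|P_I(E)|\le|I|L(E)+S_I+o(R),
\end{equation}
and equality holds in \eqref{eq_ldt} if $I$ is not $(E,R)$-resonant.
\end{theorem}
\begin{proof}
Following \cite[Section 4]{JK2}, we choose cut-offs $0<B_-<1<B_+$ and separate three ranges of eigenvalues:
\begin{equation}\label{eq_split}
\log|t-E|=u(t)+\log^+\frac{|t-E|}{B_+}-\log^+\frac{B_-}{|t-E|},
\end{equation}
where $u(t)=\log\min\{B_+,\max\{B_-,|t-E|\}\}$. Summing the left hand side over the eigenvalues gives $\log|P_I(E)|$. Integrating it against $dN$ gives $L(E)$. For the moment the cut-offs are fixed.

\smallskip
\emph{The middle range.} The function $u$ is constant outside $[-K-B_+,K+B_+]$ and has variation $2\log(B_+/B_-)$. Integration by parts and \eqref{eq_macro} give
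$$
\sum_ju(E_j)=|I|\int u\,dN+o(R).
$$

\emph{Distant eigenvalues.} The function $\min\{\log^+|f|,\log B_+\}$ is Riemann integrable. By \eqref{eq_weyl},
\begin{equation}\label{eq_S}
S_I=\sum_{n\in I}\log^+\frac{|V_n|}{B_+}-|I|\int_0^1\log^+\frac{|f|}{B_+}+o(R).
\end{equation}
The integral tends to $0$ as $B_+\to\infty$. This proves both claims about $S_I$. The function $s\mapsto\log^+(s/B_+)$ is Lipschitz with constant $1/B_+$. Hence \eqref{eq_two} and \eqref{eq_S} imply
$$
\Big|\sum_j\log^+\frac{|E_j-E|}{B_+}-S_I\Big|\le|I|\Big(\frac{K+2}{B_+}+\int_0^1\log^+\frac{|f|}{B_+}\Big)+o(R).
$$
Also $\int\log^+(|t-E|/B_+)\,dN(t)\to0$ as $B_+\to\infty$, uniformly for $|E|\le K$.

\smallskip
\emph{Close eigenvalues.} We have $\int\log^+(B_-/|t-E|)\,dN(t)\le2\Gamma B_-$. The corresponding sum over the eigenvalues is non-negative, which suffices for the upper bound. If $I$ is not resonant, then \eqref{eq_micro} gives, for large $R$,
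$$
\sum_j\log^+\frac{B_-}{|E_j-E|}=\int_{\exp(-R^{c/2})}^{B_-}\#\{j\colon|E_j-E|<s\}\,\frac{ds}s\le2\Gamma B_-|I|+CR^{1-c/2}.
$$

Insert these estimates in \eqref{eq_split} and divide by $R$. Let first $R\to\infty$, and then $B_-\to0$ and $B_+\to\infty$.
\end{proof}

\begin{cor}\label{cor_green}
Suppose that $I=[n_1,n_2]\subset[-R,R]$ is not $(E,R)$-resonant, and that $\psi$ is a solution of $H\psi=E\psi$. Then, uniformly in $m\in I$,
\begin{equation}\label{eq_green}
|\psi(m)|\le e^{o(R)}\Big(e^{-L(E)(m-n_1)}|\psi(n_1-1)|+e^{-L(E)(n_2-m)}|\psi(n_2+1)|\Big).
\end{equation}
\end{cor}
\begin{proof}
With $G=(H_I-E)^{-1}$, we have $\psi(m)=-G(m,n_1)\psi(n_1-1)-G(m,n_2)\psi(n_2+1)$. By Cramer's rule and Theorem \ref{th_ldt},
$$
\log|G(m,n_1)|=\log\frac{|P_{[m+1,n_2]}(E)|}{|P_I(E)|}\le-L(E)(m-n_1+1)-S_{[n_1,m]}+o(R),
$$
and $-S_{[n_1,m]}\le o(R)$. The entry $G(m,n_2)$ is estimated in the same way.
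\end{proof}

\section{Proof of localization: the resonance lemmas and their consequences}

By Corollary \ref{cor_green}, it remains to show that two boxes cannot be resonant at the same energy. We state two lemmas to this effect, deduce the main results from them, and prove the lemmas in Section \ref{sec_proofs}.

\subsection{Statements of the lemmas}
Put $r(R)=\lfloor R^{1/(8k+16)}\rfloor$.

\begin{lemma}[Fixed phase]\label{lem_far}
For almost every $y$, every $K>0$ and all sufficiently large $R\in2^{\mathbb N}$, the following holds. If $E'\in[-K,K]$ is an eigenvalue of $H_{[-r(R),r(R)]}$, and $I$ is a box contained in $\{n\colon R^{1/2}\le|n|\le R\}$, then $\dist(E',\sigma(H_I))>R^{-k-5}$.
\end{lemma}

\begin{lemma}[Typical phase]\label{lem_disjoint}
Fix $\alpha_2,\dots,\alpha_d$. For almost every $(\alpha_0,\alpha_1)$ and all sufficiently large $R$, any two disjoint boxes $I,I'\subset[-R,R]$ satisfy $\dist(\sigma(H_I),\sigma(H_{I'}))>R^{-10}$.
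\end{lemma}

\subsection{Proof of Theorem \ref{th_loc}}
Let $y$ satisfy the conclusions of Theorem \ref{th_rigid} and Lemma \ref{lem_far}. By Schnol's theorem \cite[Chapter VII]{Be}, the spectral measures of $H$ are supported on the set of $E$ for which $H\psi=E\psi$ has a nonzero solution with $|\psi(n)|\le C_\psi(1+|n|)$. It suffices to prove \eqref{eq_decay} for every such solution. Take $K=|E|+1$, and recall that $L(E)>0$ by Theorem \ref{th_pos}.

The box $[-r,r]$ is $(E,r)$-resonant for all large $r$. Otherwise \eqref{eq_green} would give $|\psi(0)|+|\psi(1)|\le e^{-L(E)r+o(r)}$ for infinitely many $r$, and then $\psi=0$.

Let $m>0$ be large, and choose $R\in2^{\mathbb N}$ with $2m\le R<4m$. Put $r=r(R)$ and $I=[\lceil R^{1/2}\rceil,2m]$. The operator $H_{[-r,r]}$ has an eigenvalue within $\exp(-r^{c/2})$ of $E$. Since $r$ grows like a power of $R$, Lemma \ref{lem_far} gives
$$
\dist(E,\sigma(H_I))\ge R^{-k-5}-\exp(-r^{c/2})\ge\tfrac12R^{-k-5}.
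$$
So $I$ is not $(E,R)$-resonant. By \eqref{eq_green} and the a priori bound on $\psi$, we get $|\psi(m)|\le e^{-L(E)m+o(m)}$. Negative $m$ are handled in the same way. This proves \eqref{eq_decay}.

Now let $f$ be bounded. Up to signs, the entries of the transfer matrix from $0$ to $n$ are determinants $P_I(E)$ with $|I|\le|n|+1$ and $I\subset[-|n|-1,|n|+1]$. By Theorem \ref{th_ldt}, its norm is at most $e^{L(E)|n|+o(|n|)}$. Its inverse has the same norm, because its determinant is $1$. Hence $|\psi(n)|+|\psi(n+1)|\ge e^{-L(E)|n|-o(|n|)}$.\qed

\subsection{Proof of Theorem \ref{th_sule}}
By Fubini's theorem, almost every $(\alpha_0,\alpha_1)$ satisfies the conclusions of Theorem \ref{th_rigid} (with $k=1$) and of Lemma \ref{lem_disjoint}. Let $0<\ep<1/3$, and let $\psi$ and $m$ be as in the statement. Given $n$, put
$$
R=3\max\{|m|,|n|\},\qquad r=\lfloor\ep R\rfloor,\qquad s=|n-m|-r-1.
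$$
We may assume that $R$ exceeds a threshold independent of $\psi$, since smaller $R$ can be absorbed into the constant.

The box $[m-r,m+r]\subset[-R,R]$ is $(E,R)$-resonant. Indeed, otherwise \eqref{eq_green} and Theorem \ref{th_pos} would give $|\psi(m)|<\|\psi\|_\infty$. If $s\ge0$, the box $[n-s,n+s]$ lies in $[-R,R]$ and is disjoint from $[m-r,m+r]$. By Lemma \ref{lem_disjoint}, it is not resonant. Therefore
$$
|\psi(n)|\le2e^{-L(E)s+\ep R}.
$$
For $s<0$ this bound is trivial. It remains to note that $R\le3|m|+3|n-m|$, that $L$ is bounded on $[-K,K]$, and that $\ep$ is arbitrary.\qed

\section{Proofs of the resonance lemmas}\label{sec_proofs}

\subsection{Slow and fast branches: proof of Lemma \ref{lem_far}}
We first show that, for any two real potentials $V,V'$ on a box,
\begin{equation}\label{eq_arctan}
|\arctan E_j(V')-\arctan E_j(V)|\le9\max_n|\arctan V'_n-\arctan V_n|.
\end{equation}
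Denote the maximum by $\ep$, and join $V$ to $V'$ by a path, parametrized by $[0,1]$, along which each $\arctan V_n$ is linear. The eigenvalue $E_j$ is simple, and its normalized eigenvector satisfies $\|V\psi\|\le|E_j|+2$. Hence
$$
|\dot E_j|\le\ep\sum_n(1+V_n^2)|\psi(n)|^2\le\ep\big(1+(|E_j|+2)^2\big)\le9\ep(1+E_j^2),
$$
which proves \eqref{eq_arctan}.

It is enough to consider a fixed integer $K$. Let $r=r(R)$, and let $E_j(y)$ be the eigenvalues of $H_{[-r,r]}$. The function $\arctan f$ has variation at most $3\pi J$ per period. By \eqref{eq_arctan}, each $g_j=\arctan E_j$ has variation at most $Cr^{k+1}$ on $[0,1]$. Call $y$ \emph{steep} if
$$
|g_j(y')-g_j(y)|>R^{1/4}|y'-y|\qquad\text{for some }j\text{ and some }y'\in[0,1].
$$
For fixed $j$, any disjoint family of such intervals with endpoints $y,y'$ has total length at most $Cr^{k+1}R^{-1/4}$. By the Vitali covering lemma, the steep points have outer measure at most $Cr^{k+2}R^{-1/4}\le CR^{-1/8}$.

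Now fix a box $I$ as in the statement, a branch $\Lambda_i$ of $H_I$, and an index $j$. Put $\delta=R^{-k-5}$. Let $Y$ be the set of non-steep $y$ such that $|E_j(y)|\le K$ and $|\Lambda_i(y)-E_j(y)|\le\delta$. On $I$, the numbers $n^k$ have a constant sign and modulus at least $R^{1/2}$. For $y,y'\in Y$, Lemma \ref{lem_mono} therefore gives
$$
\gamma R^{1/2}|y'-y|\le|\Lambda_i(y')-\Lambda_i(y)|\le2\delta+(1+K^2)R^{1/4}|y'-y|.
$$
For large $R$, it follows that $Y$ has diameter at most $\delta$.

There are at most $2R^2$ boxes $I$ and at most $R$ indices $j$. By \eqref{eq_number}, at most $CR^{k+1}$ branches need to be considered for each box. The conclusion thus fails on a set of outer measure at most $CR^{-1/8}+CR^{k+4}\delta$. This is summable over dyadic $R$, and the Borel--Cantelli lemma applies.\qed

\subsection{Branches moving in opposite directions: proof of Lemma \ref{lem_disjoint}}
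Let $I$ lie to the left of $I'$, and put $n_0=\max I$. The flow
$$
(\alpha_0,\alpha_1)\mapsto(\alpha_0-(2n_0+1)t,\ \alpha_1+2t),\qquad0\le t\le1,
$$
preserves the measure on $\T^2$ and changes $p(n)$ by $(2n-2n_0-1)t$. The coefficient of $t$ is at most $-1$ on $I$ and at least $1$ on $I'$. By Lemma \ref{lem_mono}, the branches of $H_I$ decrease and those of $H_{I'}$ increase, at rate at least $\gamma$. For a given pair of branches, the set of $t$ at which they are finite and $\delta$-close therefore has diameter at most $\delta/\gamma$.

By \eqref{eq_number}, at most $CR^4$ pairs of branches need to be considered. Fubini's theorem gives
$$
|\{(\alpha_0,\alpha_1)\in\T^2\colon\dist(\sigma(H_I),\sigma(H_{I'}))\le\delta\}|\le CR^4\delta.
$$
There are at most $CR^4$ pairs of boxes. With $\delta=R^{-10}$, the total exceptional measure is at most $CR^{-2}$, and the Borel--Cantelli lemma completes the proof.\qed

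\end{document}
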